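# Low Regularity Well-Posedness of the Cauchy Problem for the Einstein–Vlasov System with Bounded Particle Density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Cauchy problem for the Einstein–Vlasov system of massive particles in three space dimensions, without symmetry, when the particle density is merely bounded. In wave coordinates, we split the metric into a part $g_-$, obtained from an elliptic equation in the rest frame of each particle, and a radiative part $g_+$.

First, we construct a local solution whenever the density is bounded and compactly supported and $g_+$ has $s>\frac{13}{6}$ derivatives. The evolution preserves this class.

Secondly, we prove a uniqueness theorem of Yudovich type. It assumes no regularity of the density, and the Christoffel symbols need not be Lipschitz.

Moreover, initial data sets with metric of regularity $H^s$ and density in $L^\infty\cap H^{s-2}$, $s>\frac{13}{6}$, have a development. This covers distribution functions that jump across a hypersurface in phase space.

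## 1. Introduction

### 1.1. Background

The Einstein–Vlasov system describes a collisionless gas whose particles follow timelike geodesics of the spacetime they generate. We work on $[0,T]\times\mathbb R^3$ with $x^0=t$. Greek indices run from $0$ to $3$, and Latin indices from $1$ to $3$.

A particle has unit mass, position $x$ and coordinate velocity $v\in\mathbb R^3$. Put $v^0=1$ and $L(g,v)=(-g_{\alpha\beta}v^\alpha v^\beta)^{1/2}$. With $t$ as parameter, the geodesic equation is

$$\ddot X=\Theta(g,\dot X)\,\partial g,\qquad \big(\Theta(g,v)\partial g\big)^i=-(\Gamma^i_{\alpha\beta}-v^i\Gamma^0_{\alpha\beta})v^\alpha v^\beta. \tag{1.1}$$

Let $F(t,x,v)\ge0$ be the number density with respect to $dx\,dv$. The system reads

$$\begin{cases}G^{\mu\nu}=8\pi T^{\mu\nu},\qquad T^{\mu\nu}=|\det g|^{-1/2}\displaystyle\int v^\mu v^\nu L^{-1}F\,dv,\\[2mm] \partial_tF+v\cdot\nabla F+\operatorname{div}_v\big(\Theta(g,v)\partial g\,F\big)=0.\end{cases}\tag{1.2}$$

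The usual distribution function is $f=F/J$, where $J=|\det g|L^{-5}$. For smooth metrics it is constant along geodesics. Thus boundedness is the natural condition on $F$, and we ask whether the Cauchy problem can be solved uniquely in this class.

### 1.2. Historical results

For the vacuum equations in wave coordinates, energy methods give well-posedness in $H^s$ for $s>\frac52$ [HKM]. With Strichartz estimates, Bahouri–Chemin [BC] reached $s>\frac94$ and Tataru [Ta] reached $s>\frac{13}6$. Klainerman–Rodnianski [KR] and Smith–Tataru [ST] obtained $s>2$. See also the bounded $L^2$ curvature theorem [KRS].

Local existence for (1.2) is due to Choquet-Bruhat [CB]. Ringström [Ri] developed the Cauchy theory further, and Fajman [Fa] treated another gauge. In spherical symmetry, Rein–Rendall [RR] work with $C^1$ distribution functions. We refer to [An] for a survey. The general well-posedness results known to us differentiate the Vlasov equation and require a metric above $H^{5/2}$.

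More is known for models on flat space. Robert [Ro] and Loeper [Lo] proved uniqueness for Vlasov–Poisson with bounded density, in the spirit of Yudovich [Yu]. The Vlasov–Darwin system is treated in [SA].

For Vlasov–Maxwell, the transversality of particle paths to the light cone is the basis of the work of Glassey–Strauss [GS] and of the division lemma of Bouchut–Golse–Pallard [BGP1]. It is combined with velocity averaging in [BGP2]. Jabin–Masmoudi [JM] used it to construct particle flows in rough free fields, and Cheverry–Ibrahim [CI] studied local solvability in weak topologies. In these works the light cone is fixed.

### 1.3. Motivation

There are three obstacles for (1.2).

1. A bounded source gives only $H^1$ solutions of the wave equation, while the quasilinear problem needs more than $H^2$.
2. The force in (1.1) is not Lipschitz.
3. Two bounded densities carried by nearby flows are close only in a norm of order $-1$.

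Our starting point is the treatment of the relativistic Euler equations by Zhang [Zh], which follows an idea of Wang [Wa]. There the velocity is written as $v_++v_-$. The part $v_-$ absorbs the transported source through an elliptic operator adapted to the flow, and Strichartz estimates are applied only to $v_+$.

A kinetic gas has no single flow direction. We therefore make such a splitting for each particle, with coefficients frozen along its world line, and then integrate over the particles. The resulting identity is a variable coefficient form of the division lemma of [BGP1]. We use it in two ways.

- **On the source.** It gains one derivative. Velocity averaging [DL] gains a further $\frac14$, which exceeds the $\frac16$ lost in Tataru's estimate. This gives existence.
- **On the force.** It writes the singular part of the tidal force as a total time derivative. Together with the first use, this gives a difference estimate with logarithmic loss, and hence uniqueness.

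### 1.4. The good variables

Let $\mathcal G$ be the open set of Lorentzian matrices $a=(a_{\mu\nu})$ with $a^{00}<0$. Let $\mathcal C$ be the set of $(a,v)\in\mathcal G\times\mathbb R^3$ with $a_{\alpha\beta}v^\alpha v^\beta<0$.

**Definition 1.1.** For $(a,v)\in\mathcal C$ and $v_\mu=a_{\mu\alpha}v^\alpha$, set

$$b^i=-\frac{2a^{0i}}{a^{00}},\qquad c^{ij}=-\frac{a^{ij}}{a^{00}},\qquad m_{\mu\nu}(a,v)=\frac{16\pi\,(v_\mu v_\nu+\frac12L^2a_{\mu\nu})}{|a^{00}|\,|\det a|^{1/2}L},$$

$$R_{a,v}(\xi)=c^{ij}\xi_i\xi_j-(b\cdot\xi)(v\cdot\xi)-(v\cdot\xi)^2.\tag{1.3}$$

**Remark 1.1.** The number $|a^{00}|R_{a,v}(\xi)$ is the squared length of the covector $(-v\cdot\xi,\xi)$. This covector annihilates the timelike vector $(1,v)$, so it is spacelike. Hence $R_{a,v}$ is positive definite, uniformly on compact subsets of $\mathcal C$.

**Definition 1.2.** Let $K_{a,v}$ have Fourier transform $(1-\hat\varphi_0)/R_{a,v}$, with $\varphi_0$ as in Section 1.6. At a fixed time, define

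$$\begin{aligned}g_-(x)&=\iint m(g(y),v)\,K_{g(y),v}(x-y)\,F(y,v)\,dy\,dv,\\ g_-'(x)&=-\iint m(g(y),v)\,v\cdot\nabla K_{g(y),v}(x-y)\,F(y,v)\,dy\,dv.\end{aligned}$$

We write $g_+=g-g_-$, $dg_-=(g_-',\nabla g_-)$ and $dg_+=\partial g-dg_-$. These quantities depend only on the values of $(g,\partial_tg,F)$ at that time.

### 1.5. Wave-transport reduction

Put $\Gamma_\nu=g_{\nu\mu}g^{\alpha\beta}\Gamma^\mu_{\alpha\beta}$ and

$$\Box_gu=\partial_t^2u-\operatorname{div}\big(b(g)\partial_tu+c(g)\nabla u\big).$$

The classical formula for the Ricci tensor (see [Ri]) gives the following reduction.

**Lemma 1.1.** *There is a quadratic form $Q(g)$, depending smoothly on $g\in\mathcal G$, such that the first equation of*

$$\begin{cases}\Box_gg=Q(g)(\partial g,\partial g)+\mathcal S,\qquad \mathcal S=\displaystyle\int m(g,v)F\,dv,\\[2mm] \partial_tF+v\cdot\nabla F+\operatorname{div}_v\big(\Theta(g,v)\partial g\,F\big)=0\end{cases}\tag{1.4}$$

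*is equivalent to*

$$G_{\mu\nu}-8\pi T_{\mu\nu}=\mathcal H_{\mu\nu}:=\mathbf D_{(\mu}\Gamma_{\nu)}-\tfrac12g_{\mu\nu}\mathbf D^\alpha\Gamma_\alpha.\tag{1.5}$$

*Here $\mathbf D$ is the covariant derivative, and $\Gamma_\nu$ is treated as a one-form.*

### 1.6. Notations

- We write $\nabla=\nabla_x$, $\partial=(\partial_t,\nabla)$ and $\|\cdot\|_r=\|\cdot\|_{L^r_x}$. In mixed norms the time variable comes first.
- The function $\hat\varphi_0$ is smooth and radial, equals $1$ for $|\xi|\le1$, and vanishes for $|\xi|\ge2$. We set $\hat\varphi(\xi)=\hat\varphi_0(\xi)-\hat\varphi_0(2\xi)$.
- The letters $\lambda,\Lambda,N$ denote dyadic integers. The operator $P_{\le\lambda}$ has symbol $\hat\varphi_0(\xi/\lambda)$, and $P_1=P_{\le1}$. For $\lambda\ge2$, $P_\lambda$ has symbol $\hat\varphi(\xi/\lambda)$ and $\tilde P_\lambda=P_{\lambda/2}+P_\lambda+P_{2\lambda}$.
- We set $\|h\|_{B^\theta}=\sup_\lambda\lambda^\theta\|P_\lambda h\|_2$. Thus $H^\theta\subset B^\theta\subset H^{\theta'}$ for $\theta'<\theta$.
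- For a kernel $\Phi$ we write $\Phi_\lambda(y)=\lambda^3\Phi(\lambda y)$. We also put $\omega(y)=(1+|y|)^{-10}$.
- A pair $(g,F)$ is *confined* by compact sets $\mathcal K_0\subset\mathcal G$ and $\mathcal K\subset\mathcal C$ if $g$ takes values in $\mathcal K_0$ and $(g,v)\in\mathcal K$ on the support of $F$.
- Implicit constants depend on the confining sets and on the bounds stated in the hypotheses. They never depend on $\lambda$, $\Lambda$, $N$ or $T\le1$.

## 2. Main results

### 2.1. Statement of results

**Definition 2.1.** A distributional solution $(g,F)$ of (1.4) on $[0,T]$ is *admissible* if it is confined, $F\ge0$ is bounded and compactly supported, and for some $s>\frac{13}6$,

$$\partial g\in L^\infty H^1\cap L^2L^\infty\cap L^2B^{s-1}.$$

For such a solution, $\partial_t^2g\in L^\infty L^2$ and $F$ is weak-$*$ continuous in time. Hence the initial data $(g_0,g_1,F_0)=(g,\partial_tg,F)|_{t=0}$ are well defined.

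**Theorem 2.1.** *Let $\frac{13}6<s<\frac94$. Let $g_0$ be continuous, let $F_0\ge0$ be compactly supported, and let $(g_0,F_0)$ be confined by $\mathcal K_0,\mathcal K$. Assume*

$$\|F_0\|_{L^1\cap L^\infty}+\|dg_+(0)\|_{B^{s-1}}\le M_0.\tag{2.1}$$

*There are $T,M_1,\delta>0$, depending only on $s,M_0,\mathcal K_0,\mathcal K$, such that (1.4) has a unique admissible solution on $[0,T]$. Moreover:*

1. *The solution satisfies the energy estimate*
$$\|dg_+\|_{L^\infty B^{s-1}}+\|\partial g\|_{L^\infty H^1\cap L^2B^{s-1}}+\|F\|_{L^\infty}\le M_1.$$
2. *It satisfies the Strichartz estimate $\|\partial g\|_{L^2C^\delta}\le M_1$.*
3. *Timelike geodesics are determined by their initial position and velocity, and $F(t)$ is the push-forward of $F_0$ by the geodesic flow.*
4. *Suppose the maximal time $T^*$ of existence in this class is finite, and the solution is confined on $[0,T^*)$. Then $\int_0^{T^*}\|\partial g\|_\infty^2dt=\infty$.*
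5. *Let a sequence of data satisfy the hypotheses uniformly, with densities supported in a fixed compact set, and converge in distributions. Then the metrics converge locally uniformly, and the densities converge weak-$*$ at each time, to the solution with the limiting data.*

**Remark 2.1.**

1. Condition (2.1) allows every bounded $F_0$ with compact support in $\{|v|<1\}$. Indeed, let $\eta$ be the Minkowski metric. For large $\Lambda$, the map $g_0\mapsto\eta+(1-P_{\le\Lambda})g_-$ is a contraction near $\eta$ in the supremum norm, with constant $O(\Lambda^{-2})$. Its fixed point, with $g_1=g_-'$, has $dg_+\in H^\infty$.
2. We do not reach the vacuum threshold $s>2$, and we do not claim that $\frac{13}6$ is optimal.

**Theorem 2.2.** *Two admissible solutions of (1.4) with the same initial data coincide.*

**Theorem 2.3.** *In Theorem 2.1, assume that the data satisfy $\Gamma_\nu=0$ and the constraints $G^0{}_\nu=8\pi T^0{}_\nu$. Then $\Gamma_\nu\equiv0$, and $(g,F)$ solves the Einstein–Vlasov system (1.2).*

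**Corollary 2.4.** *Let $s>\frac{13}6$. Let $(\mathbb R^3,\bar g,k,F_0)$ satisfy the constraint equations, with $\bar g$ uniformly equivalent to the Euclidean metric. Assume that $F_0\ge0$ has compact support in $\{\bar g(v,v)<1\}$ and*

$$\nabla\bar g,\ k\in H^{s-1},\qquad F_0\in L^\infty\cap L^2_vH^{s-2}_x.$$

*Then these data have a development in wave coordinates with unit initial lapse and zero initial shift. It is unique among admissible solutions in this gauge.*

**Remark 2.2.** The corollary applies to $f_0=1_\Omega$, where $\Omega$ is a bounded Lipschitz domain in the canonical variables $(x,p)$ that is invariant under $p\mapsto-p$. Take $k=0$ and $\bar g_{ij}=\phi^4\delta_{ij}$. The constraints reduce to

$$-\Delta\phi=2\pi\phi^{-1}\int f_0\sqrt{1+\phi^{-4}|p|^2}\,dp,\qquad \phi\to1\ \text{ at infinity}.$$

The right side is bounded for $\phi\ge1$, so Schauder's theorem gives a $C^1$ solution $\phi\ge1$. For every $s<\frac52$, both $F_0$ and the right side lie in $H^{s-2}$. Hence $\nabla\phi\in H^{s-1}$.

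### 2.2. Organization of the paper

Section 3 contains the linear estimates and the division identity. Section 4 deduces Theorem 2.1 from Proposition 4.1 and the results of Section 6. Proposition 4.1 is proved in Section 5. Section 6 proves Theorem 2.2 and the uniqueness of geodesics. Section 7 proves Theorem 2.3 and Corollary 2.4.

## 3. New structures and linear estimates

In this section $g$ takes values in a compact subset of $\mathcal G$, and $A\in L^2(0,T)$ satisfies $A(t)\ge1+\|\partial g(t)\|_\infty$.

### 3.1. Energy and Strichartz estimates

**Lemma 3.1.** *Let $T\le1$ and $\|A\|_{L^1}\le1$. Suppose $(\nabla u,u')\in L^\infty L^2$ and*

$$\partial_tu=u'+h_1,\qquad \partial_tu'=\operatorname{div}\big(b(g)u'+c(g)\nabla u\big)+h_2.$$

*Put $\mathcal F=\|(\nabla u,u')(0)\|_2+\|(\nabla h_1,h_2)\|_{L^1L^2}$. If $2<p\le\infty$, $\frac1p+\frac1q=\frac12$ and $\varrho>\frac7{3p}$, then*

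$$\|(\nabla u,u')\|_{L^\infty L^2}\lesssim\mathcal F,\qquad \|P_\lambda(\nabla u,u')\|_{L^pL^q}\lesssim\lambda^\varrho\mathcal F.\tag{3.1}$$

*If also $u(t)\in L^6$ and $6<q<14$, then*

$$\|u\|_{L^2L^q}\lesssim\mathcal F.\tag{3.2}$$

*Proof.* Let first $h_1=0$. The first bound in (3.1) is the energy inequality. The second is Tataru's Strichartz estimate [Ta] for coefficients with $\partial g\in L^1L^\infty$, which loses $\frac1{3p}$ derivatives beyond the flat exponent $\frac2p$. Passing to divergence form only adds a source $O(A|\partial u|)$. Duhamel's formula gives the case $h_1\ne0$.

If $q<14$, then $p>\frac73$ and we may take $\varrho<1$. Summing over $\lambda\ge2$ and using $\|P_1u\|_q\lesssim\|u\|_6\lesssim\|\nabla u\|_2$ gives (3.2). ∎

### 3.2. Product and commutator estimates

**Lemma 3.2.** *Let $2<s<3$ and $\lambda\ge2$. Then*

$$\|\Box_gP_\lambda g-P_\lambda\Box_gg\|_2+\|P_\lambda Q(g)(\partial g,\partial g)\|_2\lesssim\lambda^{1-s}\big(A\|\partial g\|_{B^{s-1}}+A^2\|\partial g\|_{H^1}\big).$$

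*Proof.* Let $\Psi$ be smooth. Since $\|\nabla g\|_4^2\lesssim\|g\|_\infty\|\nabla^2g\|_2$, we have

$$\|\nabla\Psi(g)\|_{H^1}\lesssim\|\nabla g\|_{H^1}.\tag{3.3}$$

The paraproduct decomposition [BCD, Chapter 2] gives

$$\|\Psi(g)h\|_{B^{s-1}}\lesssim\|h\|_{B^{s-1}}+\|\nabla g\|_{H^1}\|h\|_\infty,\qquad \|\partial g\,\partial g\|_{B^{s-1}}\lesssim A\|\partial g\|_{B^{s-1}}.$$

This bounds the term with $Q$. It also gives $\|\nabla\Psi(g)\|_{B^{s-1}}\lesssim\|\partial g\|_{B^{s-1}}+A\|\partial g\|_{H^1}$.

The remaining term is $\operatorname{div}([P_\lambda,b]\partial_tg+[P_\lambda,c]\nabla g)$. Split $b=b_<+b_>$ at frequency $\lambda/16$. In $[P_\lambda,b_<]h$ only frequencies of $h$ comparable to $\lambda$ contribute. Therefore

$$\|\nabla[P_\lambda,b_<]h\|_2+\|\nabla(b_>P_\lambda h)\|_2\lesssim\lambda^{1-s}\|\nabla b\|_\infty\|h\|_{B^{s-1}},$$

$$\|\nabla P_\lambda(b_>h)\|_2\lesssim\lambda\|b_>\|_2\|h\|_\infty\lesssim\lambda^{1-s}\|\nabla b\|_{B^{s-1}}\|h\|_\infty.$$

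The same bounds hold for $c$. Taking $h=\partial g$ proves the lemma. ∎

### 3.3. The elliptic operator along a timelike curve

A kernel $\Phi$ is *annular* if $\hat\Phi$ is smooth and supported in $\frac12\le|\xi|\le2$. We put $\|\Phi\|=\|\hat\Phi\|_{C^{20}}$. Each derivative of $\Phi$ is then $O(\|\Phi\|(1+|y|)^{-20})$.

A curve $\gamma(t)$ is *regular* if $\dot\gamma$ is absolutely continuous, $|\ddot\gamma|\lesssim A$, and $(g(t,\gamma),\dot\gamma)$ stays in a fixed compact subset of $\mathcal C$. Along such a curve, $|\frac d{dt}g(t,\gamma)|\lesssim A$.

In the next two lemmas, $\gamma$ is regular, $a=g(t,\gamma)$, $v=\dot\gamma$ and $\lambda\ge2$. Also, $\Phi(t,\cdot)$ is an absolutely continuous family of annular kernels with

$$\|\Phi\|\le\alpha(t),\qquad\|\partial_t\Phi\|\le\beta(t).$$

**Lemma 3.3.** *Let $\hat k=\hat\Phi/R_{a,v}$, and set*

$$\zeta=\lambda^{-2}k_\lambda(t,x-\gamma),\qquad \zeta'=-v\cdot\nabla\zeta,\qquad e=\lambda^{-2}(\partial_tk)_\lambda(t,x-\gamma),$$

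$$E=-\dot v\,\zeta-v\,e-(b(g)-b(a))\zeta'-(c(g)-c(a))\nabla\zeta.\tag{3.4}$$

*Then*

$$\partial_t\zeta=\zeta'+e,\qquad\partial_t\zeta'=\operatorname{div}\big(b(g)\zeta'+c(g)\nabla\zeta\big)+\Phi_\lambda(t,x-\gamma)+\operatorname{div}E.\tag{3.5}$$

*Moreover,*

$$\begin{aligned}\lambda|\zeta|+|\nabla\zeta|+|\zeta'|&\lesssim\lambda^{-1}\alpha\,\omega_\lambda(x-\gamma),\\ \lambda(|e|+|E|)+|\nabla e|+|\nabla E|&\lesssim\lambda^{-1}(\beta+A\alpha)\,\omega_\lambda(x-\gamma).\end{aligned}\tag{3.6}$$

*Proof.* The first identity is the chain rule. It implies

$$\partial_t\zeta'=(v\cdot\nabla)^2\zeta-\operatorname{div}(\dot v\zeta+ve).$$

By (1.3),

$$(v\cdot\nabla)^2\zeta-\operatorname{div}\big(b(a)\zeta'+c(a)\nabla\zeta\big)=R_{a,v}(-i\nabla)\zeta=\Phi_\lambda(t,x-\gamma).$$

This proves (3.5). By Remark 1.1, $\|k\|\lesssim\alpha$ and $\|\partial_tk\|\lesssim\beta+A\alpha$. Since $|g(t,x)-a|\lesssim A|x-\gamma|$, we obtain (3.6). ∎

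The transpose of this identity controls the force.

**Lemma 3.4.** *Suppose $u$ is bounded, $\partial u\in L^\infty H^1$, and $\Box_gu=h\in L^1L^2$. For each $\mu=0,1,2,3$,*

$$\int\Phi_\lambda(t,x-\gamma)\,\partial_\mu u\,dx=\frac{d\mathsf U}{dt}+\mathsf V,$$

*where $\mathsf U$ is absolutely continuous and*

$$\begin{aligned}|\mathsf U|&\lesssim\lambda^{-1}\alpha\,(\omega_\lambda*|\partial u|)(\gamma),\\ |\mathsf V|&\lesssim\lambda^{-1}(\beta+A\alpha)(\omega_\lambda*|\partial u|)(\gamma)+\lambda^{-1}\alpha\,(\omega_\lambda*|\tilde P_\lambda h|)(\gamma).\end{aligned}$$

*Proof.* Write $b=b(g)$ and

$$W=\int(\zeta'u-\zeta\,\partial_tu+\zeta\,b\cdot\nabla u)\,dx=\int\zeta\,\big((v+b)\cdot\nabla u-\partial_tu\big)\,dx.$$

Differentiate the first expression, use (3.5) and the equation for $u$, and integrate by parts. The result is

$$\dot W=\int\Big[\Phi_\lambda u-E\cdot\nabla u+e\,(b\cdot\nabla u-\partial_tu)-\zeta h+\zeta\,(\partial_tb\cdot\nabla u-\partial_tu\operatorname{div}b)\Big]dx.$$

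Here $\int\zeta h=\int\zeta\tilde P_\lambda h$. For $\mu=i$ we have $\int\Phi_\lambda\partial_iu=-\lambda\int(\partial_i\Phi)_\lambda u$. Apply the last identity with $\partial_i\Phi$ in place of $\Phi$, and use (3.6).

For $\mu=0$, write

$$\int\Phi_\lambda\partial_tu=\frac d{dt}\int\Phi_\lambda u-\int(\partial_t\Phi)_\lambda u-\int(v^i\Phi)_\lambda\partial_iu.$$

An annular kernel is the divergence of an annular kernel of comparable norm. So the first two integrals on the right have the required bounds. The third is covered by the case $\mu=i$. ∎

Now let $X,\tilde X$ be regular curves and $Y=X-\tilde X$. Fix $\chi\in C_c^\infty(\mathbb R^3)$ equal to $1$ on the unit ball, and put

$$\Phi^1(y)=\varphi(y)-\chi(\lambda Y)\varphi(y+\lambda Y),\qquad\Phi^2(y)=(\chi(\lambda Y)-1)\varphi(y).$$

These kernels are annular, and

$$\begin{gathered}\varphi_\lambda(x-X)-\varphi_\lambda(x-\tilde X)=\Phi^1_\lambda(x-X)+\Phi^2_\lambda(x-\tilde X),\\ \|\Phi^j\|\lesssim\lambda|Y|,\qquad\|\partial_t\Phi^j\|\lesssim\lambda|\dot Y|.\end{gathered}\tag{3.7}$$

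**Lemma 3.5.** *Let $(g,F)$ be admissible, and let $\theta(t)$ satisfy $|\theta|\lesssim1$ and $|\dot\theta|\lesssim A$. Let $\Lambda\ge2$ and $\ell=\log_2\Lambda$. Then*

$$\theta\,\big[P_{\le\Lambda}\partial g(X)-P_{\le\Lambda}\partial g(\tilde X)\big]=\frac{d\mathsf U}{dt}+\mathsf V,$$

$$|\mathsf U|\lesssim\ell A|Y|,\qquad|\mathsf V|\lesssim\ell\,(A|\dot Y|+A^2|Y|).$$

*Moreover, $\mathsf U$ vanishes at every time at which $Y=0$.*

*Proof.* The frequency $\lambda=1$ contributes $O(A|Y|)$ to $\mathsf V$. For $2\le\lambda\le\Lambda$, apply Lemma 3.4 to $u=g$ and the kernels $\theta\Phi^1,\theta\Phi^2$. We may take $\alpha=C\lambda|Y|$ and $\beta=C\lambda(|\dot Y|+A|Y|)$, and we have $|\Box_gg|\lesssim A^2$. There are $\ell$ such frequencies. ∎

### 3.4. Velocity averages

Let $\sigma=s-2\in(0,\frac14)$. Assume that $(g,F)$ is confined and $\|F(t)\|_{L^1\cap L^\infty}\lesssim1$. Put

$$\rho_n=\int e^{in\cdot v}F\,dv,\qquad r(t)=1+\int_{\mathbb R^3}\langle n\rangle^{-5}\|\rho_n(t)\|_{H^\sigma}\,dn.$$

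For a smooth family $k(a,v;\cdot)$ of annular kernels, indexed by $(a,v)\in\mathcal C$, define

$$I_\lambda[h](x)=\iint k_\lambda(g(y),v;x-y)\,h(y)F(y,v)\,dy\,dv.$$

The family $k$ may change from one occurrence to the next. With $\hat k=m\hat\varphi/R_{a,v}$ we have

$$g_-=\sum_{\lambda\ge2}\lambda^{-2}I_\lambda[1],\qquad P_\lambda g_-=\lambda^{-2}I_\lambda[1]\quad(\lambda\ge4).$$

**Lemma 3.6.** *At each fixed time,*

$$\|dg_-\|_{H^1}\lesssim1,\qquad\|P_\lambda dg_-\|_\infty\lesssim\lambda^{-1}.\tag{3.8}$$

*If also $\|\partial g\|_2\lesssim1$, then*

$$\|dg_-\|_{B^{s-1}}\lesssim r,\qquad\|I_\lambda[\partial g]\|_2\lesssim\lambda^{-\sigma}\big(Ar+\|\partial g\|_{H^1}\big).\tag{3.9}$$

*Proof.* Cut off $k$ outside a neighbourhood of $\mathcal K$, and take its Fourier transform in $(a,v)$. This gives

$$I_\lambda[h]=\iint(k^{\vartheta,n})_\lambda*\big(e^{i\vartheta\cdot g}h\,\rho_n\big)\,d\vartheta\,dn,$$

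where the $k^{\vartheta,n}$ are annular and $\|k^{\vartheta,n}\|$ decreases rapidly in $(\vartheta,n)$. Since $\|\rho_n\|_{L^2\cap L^\infty}\lesssim1$, we get

$$\|I_\lambda[1]\|_\infty\lesssim1,\qquad\sum_\lambda\|I_\lambda[1]\|_2^2\lesssim1.$$

As $dg_-=\sum_{\lambda\ge2}\lambda^{-1}I_\lambda[1]$, this proves (3.8).

Let $[h]=\sup_{0<|y|\le1}|y|^{-\sigma}\|h(\cdot+y)-h\|_2$. The norm of $B^\sigma$ is equivalent to $\|h\|_2+[h]$, and $[e^{i\vartheta\cdot g}]\le|\vartheta|\|\nabla g\|_2$. Hence

$$\|e^{i\vartheta\cdot g}h\rho_n\|_{B^\sigma}\lesssim\langle\vartheta\rangle\|h\|_\infty\big(1+\|\rho_n\|_{H^\sigma}\big)+[h].$$

Taking $h=1$ and $h=\partial g$ gives (3.9). ∎

The next lemma is the averaging lemma of DiPerna–Lions [DL] on a finite time interval.

**Lemma 3.7.** *Suppose in addition that $F$ solves the second equation of (1.4), $T\le1$, and $\|\partial g\|_{L^\infty L^2}\lesssim1$. Then $\|r\|_{L^2(0,T)}\lesssim T^{(1-4\sigma)/2}$.*

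*Proof.* Put $H=\Theta\,\partial g\,F$, which is bounded in $L^2_{t,x,v}$. Extend $F$ and $H$ by zero in time. Then

$$(\partial_t+v\cdot\nabla)F=-\operatorname{div}_vH+F(0)\delta_0-F(T)\delta_T.$$

Take the Fourier transform in $(t,x)$. For $|\xi|\ge1$, put

$$\varsigma=\tau+v\cdot\xi,\qquad\varepsilon=|\xi|^{1/2},\qquad \mu(\varsigma)=\frac{1-\chi_1(\varsigma/\varepsilon)}{i\varsigma},$$

where $\chi_1\in C_c^\infty(\mathbb R)$ equals $1$ near $0$. Let $\psi$ be $e^{in\cdot v}$ times a fixed cutoff equal to $1$ on the velocity support. Then

$$\hat\rho_n=\int\psi\chi_1(\varsigma/\varepsilon)\hat F\,dv+\int\nabla_v(\psi\mu)\cdot\hat H\,dv+\int\psi\mu\,\big(\widehat{F(0)}-e^{-i\tau T}\widehat{F(T)}\big)\,dv.$$

We have $|\mu|\lesssim(\varepsilon+|\varsigma|)^{-1}$ and $|\nabla_v\mu|\lesssim|\xi|(\varepsilon+|\varsigma|)^{-2}$. Therefore

$$\|\psi\chi_1(\varsigma/\varepsilon)\|_{L^2_v}+\|\nabla_v(\psi\mu)\|_{L^2_v}+\|\mu\|_{L^2_\tau}\lesssim\langle n\rangle|\xi|^{-1/4}.$$

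Use Cauchy–Schwarz in the first two terms and Minkowski's inequality in the third. This gives $\|\rho_n\|_{L^2H^{1/4}}\lesssim\langle n\rangle$. Interpolating with $\|\rho_n\|_{L^2L^2}\lesssim T^{1/2}$ and integrating in $n$ completes the proof. ∎

We also use the superposition principle [AGS, Theorem 8.2.1]. It states that a narrowly continuous nonnegative solution of a continuity equation, whose Borel velocity field is square integrable against it, is the family of time marginals of a measure on integral curves. For an admissible solution it gives the following.

**Lemma 3.8.** *There is a finite measure on solutions $X$ of (1.1) whose image under $X\mapsto(X(t),\dot X(t))$ is $F(t)\,dx\,dv$ for every $t$. Almost every such curve is regular.*

Here we choose a Borel representative of $\partial g$ bounded by $A(t)$.

## 4. Proof of Theorem 2.1

### 4.1. Reduction to an a priori estimate

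For dyadic $N$, or $N=\infty$, consider the second equation of (1.4) together with

$$\Box_gg=Q(g)(\partial g,\partial g)+P_{\le N}\mathcal S.\tag{4.1}$$

In Sections 4 and 5 we put

$$A=1+\|\partial g\|_\infty,\qquad\mathcal E(t)=1+\|\partial g-P_{\le N}dg_-\|_{B^{s-1}}.$$

**Proposition 4.1.** *Let $\frac{13}6<s<\frac94$ and $T\le1$. Let $(g,F)$ be a confined solution of this system, with $F\ge0$ compactly supported and $\|F(t)\|_{L^1\cap L^\infty}\le M$. Assume that $\mathcal E$ is bounded, that $\partial g\in L^2C^{\delta'}$ for some $\delta'>0$, and that $\|A\|_{L^2(0,T)}\le1$. Then*

$$\sup_{[0,T]}\mathcal E\le C,\qquad\|\partial g\|_{L^2C^\delta}+\|\partial g\|_{L^2B^{s-1}}\le CT^\kappa.$$

*Here $\delta,\kappa>0$ depend only on $s$. The constant $C$ depends only on $s$, $M$, $\mathcal E(0)$ and the confining sets.*

### 4.2. Proof of Theorem 2.1 by using Proposition 4.1

**Step 1: Approximate solutions.** By (2.1) and (3.8), $\|\partial g(0)\|_{H^1}\lesssim1$. For large $N$, take the data $(P_{\le N}g_0,P_{\le N}g_1,F_0)$. Then $P_{\le N}g_0\to g_0$ uniformly, and $\|g_0-P_{\le N}g_0\|_2\lesssim N^{-2}$.

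The kernels defining $dg_-$ are smooth in the frozen metric. Hence this change of data alters $P_\lambda dg_-$ by $O(\lambda^{-1}N^{-2})$ in $L^2$. It follows that $\mathcal E(0)\lesssim1$, uniformly in $N$.

For a metric smooth in $x$, the density is the push-forward of $F_0$ along (1.1). Therefore

$$P_{\le N}\mathcal S=\int m(g(X),\dot X)\,(\varphi_0)_N(x-X)\,F_0(z)\,dz,$$

where $X$ is the geodesic with initial data $z$. For fixed $N$, this expression is bounded in every $H^j$. It is Lipschitz in $(g,\partial g)\in L^\infty$ on sets where $\nabla\partial g$ is bounded.

The standard iteration for quasilinear wave equations thus gives a local solution $(g^N,F^N)$ with $\partial g^N\in C_tH^j$ for all $j$. By the tame energy estimates, it continues as long as it is confined and $\int A\,dt<\infty$.

**Step 2: A uniform time interval.** Fix compact neighbourhoods of $\mathcal K_0$ and $\mathcal K$ in $\mathcal G$ and $\mathcal C$. At a fixed point $x$, the metric changes at rate $O(A)$. The pair $(g,v)$ changes at the same rate along geodesics. Hence there is $\varepsilon\in(0,1]$ such that the solution is confined by these neighbourhoods while $\|A\|_{L^2(0,t)}\le\varepsilon$.

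Mass is conserved, and Liouville's theorem preserves $\|F^N/J\|_{L^\infty}$. So Proposition 4.1 applies and gives

$$\|A\|_{L^2(0,t)}\le t^{1/2}+Ct^\kappa.$$

Choose $T$ so that $T^{1/2}+CT^\kappa\le\varepsilon/2$. By continuity, the approximate solutions exist on $[0,T]$ and satisfy the bounds of the proposition.

**Step 3: Passage to the limit.** By (3.8), $\partial g^N$ is bounded in $L^\infty H^1$. By the equation, $\partial_t^2g^N$ is bounded in $L^\infty L^2$. Along a subsequence,

- $g^N\to g$ locally uniformly;
- $\partial g^N\to\partial g$ in $C([0,T];L^4_{\rm loc})$;
- $F^N(t)\rightharpoonup F(t)$ weak-$*$ for every $t$.

These convergences allow passage to the limit in both equations. They also give $P_{\le N}dg_-^N(t)\to dg_-(t)$ in distributions.

The limit is admissible, satisfies (1) and (2), and obeys

$$\|F(t)/J\|_{L^\infty}\le\|F_0/J\|_{L^\infty}.\tag{4.2}$$

It is unique by Theorem 2.2. Statement (3) follows from Lemma 3.8 and Proposition 6.1 below. The same compactness argument, together with uniqueness, proves (5).

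**Step 4: Continuation.** Suppose the solution is confined on $[0,T^*)$, with $T^*<\infty$ and $A\in L^2(0,T^*)$. By uniqueness, it agrees with the local solution started at any earlier time. So (4.2) bounds $F$ on $[0,T^*)$.

Apply Proposition 4.1 with $N=\infty$ on $[t_0,t]$, where $t_0$ is close to $T^*$ and $t\uparrow T^*$. It bounds $\mathcal E$ uniformly. Restarting near $T^*$ extends the solution, which proves (4). ∎

## 5. Proof of Proposition 4.1

**Step 1: Low order bounds.** We have $\|Q(g)(\partial g,\partial g)\|_2\lesssim A\|\partial g\|_2$ and $\|\mathcal S\|_2\lesssim1$. Lemma 3.1 and Gronwall's inequality give $\|\partial g\|_2\lesssim1$. Lemmas 3.6 and 3.7 then yield

$$\|\partial g\|_{H^1}\lesssim\mathcal E,\qquad\|\partial g\|_{B^{s-1}}\lesssim\mathcal E+r,\qquad\|r\|_{L^2}\lesssim T^{(1-4\sigma)/2}.\tag{5.1}$$

**Step 2: The equation for $g_-$.** Fix $\lambda\ge4$. Write the kernel of $P_\lambda P_{\le N}$ as $\tilde\varphi_\lambda$. The annular kernel $\tilde\varphi$ belongs to a finite family independent of $\lambda$ and $N$.

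Apply Lemma 3.3 along each geodesic with $\Phi=m(a,v)\tilde\varphi$, and integrate against the measure of Lemma 3.8. The integrals of $\zeta$ and $\zeta'$ are

$$Z_\lambda=P_\lambda P_{\le N}g_-,\qquad Z'_\lambda=P_\lambda P_{\le N}g_-'.$$

They satisfy (3.5) with source $P_\lambda P_{\le N}\mathcal S$ and integrated errors $e_\lambda,E_\lambda$. We claim that

$$\|\nabla e_\lambda\|_2+\|\operatorname{div}E_\lambda\|_2\lesssim\lambda^{1-s}(Ar+\mathcal E).\tag{5.2}$$

Since $\partial g(t)$ is continuous for almost every $t$, the chain rule and (1.1) give

$$\dot a=(\partial_t+v\cdot\nabla)g(\gamma),\qquad \dot v=\Theta(a,v)\partial g(\gamma).$$

So $\nabla e_\lambda$, and the divergence of the first two terms of (3.4), have the form $\lambda^{-1}I_\lambda[\partial g]$. They satisfy (5.2) by (3.9).

For the third term of (3.4), let $y=\gamma(t)$ and write

$$\operatorname{div}\big[(b(g)-b(a))\zeta'\big]=\zeta'\operatorname{div}b(g)+\big(b(g(x))-b(g(y))\big)\cdot\nabla\zeta'.$$

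The first summand integrates to $Z'_\lambda\operatorname{div}b(g)$. By (3.9), this is $O(\lambda^{1-s}Ar)$ in $L^2$.

In the second summand, expand $b(g(x))$ about $y$ to first order. Multiplication by a coordinate preserves annular kernels, so the linear term again gives $\lambda^{-1}I_\lambda[\partial g]$. Since $\int F\,dv\lesssim1$, the remainder is bounded by

$$C\lambda^{-2}\int_0^1\!\!\int\omega_\lambda(z)\,\big|\nabla^2(b(g))(x-\vartheta z)\big|\,dz\,d\vartheta.$$

By (3.3), its $L^2$ norm is $O(\lambda^{-2}\mathcal E)$. The fourth term of (3.4) is treated in the same way. This proves (5.2).

**Step 3: Energy estimate.** Put

$$(u_\lambda,u'_\lambda)=(P_\lambda g-Z_\lambda,\ P_\lambda\partial_tg-Z'_\lambda).$$

This pair satisfies the system of Lemma 3.1 with

$$h_1=-e_\lambda,\qquad h_2=(\Box_gP_\lambda g-P_\lambda\Box_gg)+P_\lambda Q(g)(\partial g,\partial g)-\operatorname{div}E_\lambda.$$

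The matter source has cancelled. By Lemma 3.2, (5.1) and (5.2),

$$\|(\nabla h_1,h_2)\|_2\lesssim\lambda^{1-s}(A^2\mathcal E+Ar).\tag{5.3}$$

Apply (3.1) and take the supremum over $\lambda\ge4$. The frequencies $\lambda\le2$ are controlled by Step 1. We obtain

$$\mathcal E(t)\lesssim\mathcal E(0)+\|A\|_{L^2}\|r\|_{L^2}+\int_0^tA^2\mathcal E\,dt'.$$

Gronwall's inequality gives $\mathcal E\lesssim1$. The bound in $L^2B^{s-1}$ follows from (5.1).

**Step 4: Strichartz estimate.** The pair $(u_\lambda,u'_\lambda)$ has spatial frequency comparable to $\lambda$. By (3.1), (5.3) and Bernstein's inequality,

$$\|(\nabla u_\lambda,u'_\lambda)\|_{L^2L^\infty}\lesssim T^{\frac12-\frac1p}\lambda^{\frac3q+\varrho+1-s}.$$

As $p\downarrow2$ and $\varrho\downarrow\frac7{3p}$, the exponent of $\lambda$ tends to $\frac{13}6-s<0$. Fix $p$ and $\varrho$ so that it equals $-2\delta$, with $0<\delta<\frac12$.

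By (3.8), $|\nabla Z_\lambda|+|Z'_\lambda|\lesssim\lambda^{-1}$. Summing over $\lambda$ gives $\|\partial g\|_{L^2C^\delta}\lesssim T^\kappa$. ∎

## 6. Proof of Theorem 2.2

### 6.1. Uniqueness of timelike geodesics

We begin with a fixed metric.

**Proposition 6.1.** *Let $(g,F)$ be admissible, with $\partial g\in L^2C^\delta$ for some $\delta>0$. Two timelike solutions of (1.1) with the same position and velocity at one time coincide.*

*Proof.* The statement is local in time, and the two directions of time are treated alike. So assume that $X,\tilde X$ are regular and agree to first order at $t=0$. Take $A=1+\|\partial g\|_{C^\delta}$.

Let $\Theta,\tilde\Theta$ be the coefficients in (1.1) along the two curves. Then

$$\ddot Y=(\Theta-\tilde\Theta)\partial g(\tilde X)+\Theta\big[\partial g(X)-\partial g(\tilde X)\big],\qquad|\Theta-\tilde\Theta|\lesssim|\dot Y|+A|Y|.$$

Frequencies above $\Lambda$ contribute $O(A\Lambda^{-\delta})$ to the bracket. Apply Lemma 3.5 to the others, and put $\mathcal D=\ell|Y|+|\dot Y-\mathsf U|$. Then $|\dot Y|\lesssim A\mathcal D$, and

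$$\mathcal D(t)\le C\Lambda^{-\delta}+C\ell\int_0^tA^2\mathcal D\,dt'.$$

Hence $\mathcal D(t)\le C\Lambda^{-\delta}\exp(C\ell\int_0^tA^2)$. For small $t$, this tends to zero as $\Lambda\to\infty$. ∎

### 6.2. The difference of two solutions

Let $(g,F)$ and $(\tilde g,\tilde F)$ be admissible solutions with the same data, and put $w=g-\tilde g$. The set of times at which $(g,\partial_tg,F)=(\tilde g,\partial_t\tilde g,\tilde F)$ is closed. So it suffices to prove uniqueness on a short interval $[0,T]$.

**Step 1: Exponents and a coupling.** Choose $s>\frac{13}6$ valid for both solutions. Fix $p$ and $q$ with

$$\tfrac73<p<\min\{3,\,2(s-1)\},\qquad\tfrac1p+\tfrac1q=\tfrac12.$$

Then $6<q<14$. Interpolation gives

$$\|P_\lambda\partial g\|_p\lesssim\lambda^{-2(s-1)/p}\|\partial g\|_{B^{s-1}}^{2/p}\|\partial g\|_\infty^{1-2/p}.$$

Since $2(s-1)>p$, it follows that $\nabla\partial g\in L^2L^p$. We may therefore choose $A\in L^2(0,T)$ such that

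$$1+\|\partial g\|_\infty+\|\partial^2g\|_p+\big\||\partial g|^2\big\|_p\le A,\tag{6.1}$$

and likewise for $\tilde g$. For $\partial_t^2g$ we have used the equation. After shortening the interval, $\|A\|_{L^2}$ is as small as we wish.

Take the measures of Lemma 3.8 for the two solutions, and glue them along their common initial marginal. This gives a finite measure $\Pi$ on pairs $(X,\tilde X)$, with $Y=X-\tilde X$ satisfying $Y(0)=\dot Y(0)=0$. Since $\|w\|_\infty\le2\int A\,dt$ is small, both curves are regular for $g$.

Write $\|\cdot\|_\Pi$ for the norm of $L^3(\Pi)$, and set

$$y_0=\|Y\|_\Pi,\qquad y_1=\|\dot Y\|_\Pi.$$

The spatial densities are bounded and have finite mass. Hence $\|h(X)\|_\Pi\lesssim\|h\|_j$ for $j\ge3$. By duality, the push-forward of $\alpha\Pi$ under $X(t)$ has a density of size $O(\|\alpha\|_\Pi)$ in $L^1\cap L^3$. Young's inequality then gives

$$\Big\|\int\alpha\,\omega_\lambda(\cdot-X)\,d\Pi\Big\|_j\lesssim\begin{cases}\|\alpha\|_\Pi,&j=2,3,\\ \lambda^{1-3/q}\|\alpha\|_\Pi,&j=q.\end{cases}\tag{6.2}$$

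The same statements hold for $\tilde X$. We use the exponent $3$ so that the elliptic part of $w$ is controlled in $L^q$.

Let $m,\Theta$ denote the coefficients evaluated at $(g(X),\dot X)$. Let $\tilde m,\tilde\Theta$ denote their values at $(\tilde g(\tilde X),\dot{\tilde X})$. Since $w(t)\in L^2$, we have $\|w\|_6\lesssim\|\nabla w\|_2$. Therefore

$$\|m-\tilde m\|_\Pi+\|\Theta-\tilde\Theta\|_\Pi\lesssim y_1+Ay_0+\|\partial w\|_2.\tag{6.3}$$

**Step 2: The difference of the metrics.** Subtracting the equations gives

$$\Box_gw=h^0+S^0+S^1,$$

where

$$\begin{aligned}h^0={}&\operatorname{div}\big[(b(g)-b(\tilde g))\partial_t\tilde g+(c(g)-c(\tilde g))\nabla\tilde g\big]\\&+Q(g)(\partial g,\partial g)-Q(\tilde g)(\partial\tilde g,\partial\tilde g),\end{aligned}$$

$$S^0=\int(m-\tilde m)\,\delta_{\tilde X}\,d\Pi,\qquad S^1=\int m\,(\delta_X-\delta_{\tilde X})\,d\Pi.$$

By (6.1) and (6.3),

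$$\|h^0\|_2\lesssim A\big(\|\partial w\|_2+\|w\|_q\big),\qquad\|S^0\|_2\lesssim y_1+Ay_0+\|\partial w\|_2.\tag{6.4}$$

By (3.7) and (6.2),

$$\|P_\lambda S^1\|_{L^2\cap L^3}\lesssim\lambda y_0.\tag{6.5}$$

This also holds for $\lambda=1$, with $\varphi_0$ in place of $\varphi$.

Fix $\Lambda\ge2$ and $\ell=\log_2\Lambda$. We remove $P_\lambda S^1$, $\lambda\ge2$, by applying Lemma 3.3 along $X$ and $\tilde X$.

- For $\lambda\le\Lambda$, use the kernels $m\Phi^1$ and $m\Phi^2$. They have $\alpha\lesssim\lambda|Y|$ and $\beta\lesssim\lambda(|\dot Y|+A|Y|)$.
- For $\lambda>\Lambda$, use the kernels $m\varphi$ and $-m\varphi$. They have $\alpha\lesssim1$ and $\beta\lesssim A$.

Integrate against $\Pi$ and sum over $\lambda\ge2$. We obtain $Z,Z',e,E$ satisfying (3.5) with source $(1-P_1)S^1$. By (3.6) and (6.2),

$$\begin{gathered}\|(\nabla Z,Z')\|_2\lesssim\ell y_0+\Lambda^{-1},\qquad\|Z\|_q\lesssim y_0+\Lambda^{-1},\\ \|\nabla e\|_2+\|\operatorname{div}E\|_2\lesssim\ell\,(y_1+Ay_0)+A\Lambda^{-1}.\end{gathered}\tag{6.6}$$

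Define the finite nondecreasing function

$$\mathcal F(t)=\Lambda^{-1}+\int_0^t\Big(\|h^0\|_2+\|S^0\|_2+\|P_1S^1\|_2+\|\nabla e\|_2+\|\operatorname{div}E\|_2\Big)dt'.$$

The pair $(u,u')=(w-Z,\partial_tw-Z')$ has initial energy norm $O(\Lambda^{-1})$. Lemma 3.1 and (6.6) give

$$\|\partial w(t)\|_2\lesssim\mathcal F(t)+\ell y_0(t),\qquad\|u\|_{L^2(0,t;L^q)}\lesssim\mathcal F(t).\tag{6.7}$$

In particular,

$$\int_0^tA\|w\|_q\,dt'\lesssim\|A\|_{L^2}\mathcal F(t)+\int_0^tAy_0\,dt'.$$

Insert (6.4)–(6.7) in the definition of $\mathcal F$, and absorb the term $\|A\|_{L^2}\mathcal F(t)$. This yields

$$\mathcal F(t)\lesssim\Lambda^{-1}+\int_0^t\big[A\mathcal F+\ell(y_1+Ay_0)\big]dt'.\tag{6.8}$$

**Step 3: The difference of the trajectories.** By (1.1),

$$\begin{aligned}\ddot Y={}&(\Theta-\tilde\Theta)\partial\tilde g(\tilde X)+\Theta\big[P_{>\Lambda}\partial g(X)-P_{>\Lambda}\partial\tilde g(\tilde X)\big]\\&+\Theta\big[P_{\le\Lambda}\partial g(X)-P_{\le\Lambda}\partial g(\tilde X)\big]+\Theta\,P_{\le\Lambda}\partial w(\tilde X).\end{aligned}$$

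The first term is controlled by (6.3). The second is $O(\Lambda^{-1/2})$ in $L^3(\Pi)$, because $\partial g,\partial\tilde g\in L^\infty H^1$. We apply Lemma 3.5 to the third.

In the fourth term, the frequency $\lambda=1$ contributes $O(\|\partial w\|_2)$. For $2\le\lambda\le\Lambda$, apply Lemma 3.4 to $w$ along $\tilde X$, with kernel $\Theta\varphi$. Here $\alpha\lesssim1$ and $\beta\lesssim A$. Using $\|\omega_\lambda*h\|_3\lesssim\lambda^{1/2}\|h\|_2$ and (6.5), we find

$$\|\mathsf U_\lambda\|_\Pi\lesssim\lambda^{-1/2}\|\partial w\|_2,$$

$$\|\mathsf V_\lambda\|_\Pi\lesssim\lambda^{-1/2}\big(A\|\partial w\|_2+\|h^0\|_2+\|S^0\|_2\big)+y_0.$$

Adding all contributions gives $\ddot Y=\dot{\mathsf U}+\mathsf V$, with $\mathsf U(0)=0$ and

$$\begin{aligned}\|\mathsf U\|_\Pi&\lesssim\ell Ay_0+\|\partial w\|_2,\\ \|\mathsf V\|_\Pi&\lesssim\ell\,(Ay_1+A^2y_0)+A\|\partial w\|_2+\|h^0\|_2+\|S^0\|_2+\Lambda^{-1/2}.\end{aligned}\tag{6.9}$$

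**Step 4: Conclusion.** Put

$$\mathcal D=\ell y_0+\|\dot Y-\mathsf U\|_\Pi+\mathcal F.$$

For fixed $\Lambda$, this function is bounded. By (6.7) and (6.9),

$$\|\partial w\|_2\lesssim\mathcal D,\qquad y_1\lesssim A\mathcal D.$$

We also have

$$y_0(t)\le\int_0^ty_1\,dt',\qquad\|\dot Y-\mathsf U\|_\Pi(t)\le\int_0^t\|\mathsf V\|_\Pi\,dt'.$$

The time integral of $\|h^0\|_2+\|S^0\|_2$ is at most $\mathcal F(t)$. Hence (6.8) and (6.9) give

$$\mathcal D(t)\le C\Lambda^{-1/2}+C\ell\int_0^tA^2\mathcal D\,dt',$$

with $C$ independent of $\Lambda$.

If $\|A\|_{L^2(0,T)}$ is small enough, Gronwall's inequality gives $\mathcal D\le C\Lambda^{-1/4}$. Letting $\Lambda\to\infty$ yields $\partial w=0$ and $Y=0$ for $\Pi$-almost every pair. Thus $g=\tilde g$ and $F=\tilde F$. ∎

## 7. Proof of Theorem 2.3 and Corollary 2.4

### 7.1. Proof of Theorem 2.3

For each approximate solution, $F^N$ is transported by the geodesic flow of $g^N$. Hence its stress tensor satisfies

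$$\partial_\mu\big(|\det g|^{1/2}T^\mu{}_\nu\big)=\tfrac12|\det g|^{1/2}\,\partial_\nu g_{\alpha\beta}\,T^{\alpha\beta}.$$

This identity passes to the limit, so $\mathbf D_\mu T^\mu{}_\nu=0$.

The metric is continuous, with $\partial^2g\in L^2_{\rm loc}$ and $\partial g\in L^4_{\rm loc}$ in spacetime. Mollifying it shows that $\mathbf D_\mu G^\mu{}_\nu=0$ in distributions. By (1.5), $\mathbf D_\mu\mathcal H^\mu{}_\nu=0$. In coordinates,

$$2\mathcal H^\mu{}_\nu=g^{\mu\alpha}\partial_\alpha\Gamma_\nu+g^{\mu\alpha}\partial_\nu\Gamma_\alpha-\delta^\mu_\nu g^{\alpha\beta}\partial_\alpha\Gamma_\beta+O(\partial g)\Gamma,\tag{7.1}$$

where the last term is bilinear in $(\partial g,\Gamma)$, with coefficients smooth in $g$.

On taking the divergence, the second derivatives of $\Gamma$ from the second and third terms cancel. Dividing by $g^{00}$, we obtain

$$\Box_g\Gamma_\nu=h_\nu,\qquad|h|\lesssim|\partial g||\partial\Gamma|+\big(|\partial^2g|+|\partial g|^2\big)|\Gamma|.$$

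Choose $p$, $q$ and $A$ as in (6.1). Then

$$\|h\|_2\lesssim A\big(\|\partial\Gamma\|_2+\|\Gamma\|_q\big).$$

This is integrable in time, because $\partial\Gamma\in L^\infty L^2$ and $\Gamma\in L^\infty H^1\cap L^2L^\infty$.

Next we identify the initial data of $\Gamma$. The function $\partial g$ is continuous in time with values in $L^4$. The functions $\nabla\partial g$ and $\mathcal S$ are weakly continuous in $L^2$, and by (1.4) so is $\partial_t^2g$. Thus (1.5) holds at $t=0$.

The constraints therefore give $\mathcal H^0{}_\nu(0)=0$. Since $\Gamma(0)=0$, formula (7.1) reduces to $g^{00}\partial_t\Gamma_\nu(0)=0$.

Lemma 3.1 now gives

$$\|h\|_{L^1(0,t;L^2)}\lesssim\|A\|_{L^2(0,t)}\|h\|_{L^1(0,t;L^2)}.$$

So $h=0$ and $\Gamma=0$ for small $t$. Repeating the argument covers $[0,T]$. By (1.5), the Einstein equations hold. ∎

### 7.2. Proof of Corollary 2.4

Lowering $s$ if necessary, assume $s<\frac94$. At $t=0$, set

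$$g_{00}=-1,\qquad g_{0i}=0,\qquad g_{ij}=\bar g_{ij},\qquad\partial_tg_{ij}=-2k_{ij}.$$

The conditions $\Gamma_\nu=0$ determine $\partial_tg_{0\nu}$ as linear combinations of $\nabla\bar g$ and $k$, with coefficients smooth in $\bar g$. Such coefficients are multipliers on $H^{s-1}$. Hence $\partial g(0)\in H^{s-1}$.

Moreover, $r(0)\lesssim1+\|F_0\|_{L^2_vH^{s-2}_x}$. By Lemma 3.6, $dg_-(0)\in B^{s-1}$, so (2.1) holds. Theorems 2.1, 2.2 and 2.3 complete the proof. ∎
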